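\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\title[A lifting principle without a volume hypothesis]{On the pluricanonical map of varieties of general type: a lifting principle without a volume hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\leQ}{\leq_{\bQ}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
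\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $V$ be a smooth projective $n$-fold of general type. Suppose that, for each $j<n$, every subvariety of dimension at most $j$ through a very general point has a generically finite $m$-canonical map for some $m\leq\rho_j$. We show that the $m$-canonical map of $V$ is birational for all $m\geq(4n)^{28n}(\rho_1\cdots\rho_{n-1})^5$. Nothing is assumed about the volume or the plurigenera of $V$.
\end{abstract}
\maketitle

\section{\bf Introduction}

For a smooth projective variety $V$ of general type, let $r(V)$ be the least positive integer such that the pluricanonical map $\varphi_m$ is birational for all $m\geq r(V)$. By Hacon--McKernan \cite{HM}, Takayama \cite{Tak} and Tsuji \cite{Tsu}, $r(V)$ has a maximum $r_n$ in each dimension $n$. One has $r_1=3$, $r_2=5$ by Bombieri \cite{Bom}, and $27\leq r_3\leq57$ by Iano-Fletcher \cite{IF}, Chen--Chen \cite{CC} and Chen \cite{Chen}. Esser--Totaro--Wang \cite{ETW} showed that $r_n$ grows at least doubly exponentially.

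Upper bounds for $r(V)$ are usually obtained by lifting pluricanonical forms from subvarieties that move in $V$. This requires some positivity of $V$ to begin with, and two hypotheses are in use. The first, due to Koll\'ar \cite{Kol86}, is that $P_k(V)\geq2$ for a given $k$. For example, Hu--Yan \cite{HY} proved the optimal bound $r(V)\leq14$ for $3$-folds with $P_3\geq2$ by studying the surfaces of a tricanonical pencil. Building on this, Yu \cite{Yu} obtained the same bound when $p_g>0$. The second hypothesis is that the volume is large. After work of Todorov \cite{Tod} and Chen--Jiang \cite{CJ}, Chen--Liu \cite{CL} proved the \emph{lifting principle}: $r(V)\leq r_{n-1}$ once the volume exceeds a constant depending on $n$.

Without these hypotheses, \cite{HM,Tak} bound $r(V)$ in terms of the volumes of the subvarieties through a very general point, \emph{including $V$ itself}. The volume of $V$ is then controlled by a boundedness argument. In dimension three it can instead be controlled through the classification of terminal singularities, and Bie--Du--Yu \cite{BDY} recently found its minimum $1/420$.

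Here we show that the proper subvarieties alone control $r(V)$, polynomially and in every dimension. For a variety $F$ of general type, let $g(F)$ be the least $m$ for which the $m$-canonical map of a smooth model of $F$ is generically finite. Let $\rho_j(V)$ be the largest value of $g(F)$ among the subvarieties $F$ with $1\leq\dim F\leq j$ that pass through a very general point of $V$.

\begin{thm}\label{main}
Let $V$ be a smooth projective $n$-fold of general type, $n\geq2$, and put $\rho=\rho_1(V)\cdots\rho_{n-1}(V)$. Then:
\begin{enumerate}
\item $\varphi_m$ is birational onto its image for all $m\geq(4n)^{28n}\rho^5$;
\item if $P_k(V)\geq1$, then $\varphi_m$ is birational onto its image for all $m\geq(4n)^{8n}k^2\rho^{10/9}$.
\end{enumerate}
\end{thm}

In the other direction, $\rho_j(V)\leq r(V)$ for every $j$. So, up to a power and a singly exponential factor, the index of $V$ can be read from a single moving divisor.

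\begin{cor}\label{cor}
Let $n\geq2$.
\begin{enumerate}
\item Every smooth projective $n$-fold $V$ of general type has a covering family of prime divisors whose very general member $D$ satisfies
$$r(D)\leq r(V)\leq(4n)^{28n}\,r(D)^{5(n-2)}.$$
\item $r_n\leq(4n)^{28n}(r_2r_3\cdots r_{n-1})^5$.
\end{enumerate}
\end{cor}

Neither factor in Theorem \ref{main}(1) can be dropped.

\begin{exmp}
A smooth hypersurface $X_{2n+4}\subset\bP(1^{n+1},n+2)$ has a finite canonical map, so $\rho=1$, while $r=n+2$. For the $n$-folds of \cite{ETW}, $r$ is doubly exponential in $n$, hence exceeds $(4n)^{28n}$ for large $n$.
\end{exmp}

The theorem does not determine $r_3$, nor any higher $r_n$. The constants and exponents are not claimed to be optimal, and for $n=3$ the bound is far weaker than $57$. Its content is that an index much larger than $(4n)^{28n}$ is always inherited from a proper subvariety.

The main difficulty is that $K_V$ might be very small in all directions at once, so that no subvariety of $V$ is singled out. To deal with this, we study local positivity on the projective cone $Y$ over the canonical model. A gap between two successive minima of the polarization of $Y$ produces a subvariety $Z\subset Y$ with small canonical class. If $Z$ lies over a proper subvariety of $V$, then $\rho$ bounds the gap. Otherwise the tautological $n$-form of $Y$ restricts to a nonzero top form on $Z$, and Hodge theory bounds the gap. The same Hodge-theoretic estimate, applied to $Y$ itself, completes the proof.

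Several ideas are borrowed. Producing subvarieties from such gaps is the method of Ein--K\"uchle--Lazarsfeld \cite{EKL}, Hwang--Keum \cite{HK}, Nakamaye \cite{Nak} and Ambro--Ito \cite{AI}. Bounding a denominator by a Betti number, through Euler's function, comes from Fujino--Mori \cite{FM}. The Betti number is estimated by Bernstein's counting argument \cite{Ber}.

We work over $\bC$ and use the following notation:
\begin{itemize}
\item[$\diamond$] $P_k(V)=h^0(V,kK_V)$, and `$\sim_{\bQ}$' is $\bQ$-linear equivalence;
\item[$\diamond$] `$D\leq D'$' compares the coefficients of two $\bQ$-divisors;
\item[$\diamond$] for $H$ ample and $\lambda$ real, `$D\leQ\lambda H$' means that $D\leq D'\sim_{\bQ}\lambda'H$ for some $\bQ$-divisor $D'$ and some rational $\lambda'\leq\lambda$.
\end{itemize}

\section{\bf Preliminaries}

\subsection{Varieties and divisors}
The invariants $r$ and $g$ of a singular variety are those of a smooth model. A subvariety $F$ through a very general point of $V$ is birational to a general fiber of a fibration on a generically finite cover of $V$. Hence the $m$-canonical forms of $V$ induce $m$-canonical forms on a smooth model of $F$, with the same ratios. It follows that $F$ is of general type and
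\begin{equation}\label{eq:restrict}
g(F)\leq g(V),\qquad r(F)\leq r(V).
\end{equation}

The following observation converts rational functions into lower bounds for the degrees of curves.

\begin{lem}\label{lem:function}
Let $W$ be a normal projective variety, $H$ an ample $\bQ$-divisor, and $G$ an effective $\bQ$-divisor with $G\leQ\lambda H$. Let $z\in W$ be a general point and $C$ an irreducible curve through $z$. If some rational function $h$ with $\dv h+G\geq0$ is nonconstant on $C$, then $\mult_zC\leq\lambda\,(H\cdot C)$.
\end{lem}

\begin{proof}
Fix $G'\geq G$ with $G'\sim_{\bQ}\lambda'H$ and $\lambda'\leq\lambda$. Take for $z$ any smooth point outside $\Supp G'$. The divisor $\dv(h-h(z))+G'$ is effective, has multiplicity at least one at $z$, and does not contain $C$. Intersect it with $C$.
\end{proof}

\subsection{Local positivity}
Let $H$ be an ample $\bQ$-divisor on a normal projective variety $W$ of dimension $d$. The Seshadri constant at a smooth point $x$ is
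$$\eps(H;x)=\inf_{C\ni x}\frac{H\cdot C}{\mult_xC}.$$
It takes its maximal value at very general points.

\begin{lem}\label{lem:adjoint}
Let $L$ be an ample $\bQ$-Cartier Weil divisor on $W$.
\begin{enumerate}
\item If $\eps(L;x)>d+1$, then $|K_W+L|$ defines an immersion at $x$.
\item If $\eps(L;x)>2d$ for very general $x$, then $|K_W+L|$ defines a birational map.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mu\colon W'\to W$ be a log resolution that is an isomorphism over the smooth locus. Apply Kawamata--Viehweg vanishing on the blow-up of $W'$ at one or two points. It shows that $K_{W'}+\lceil\mu^*L\rceil$ generates $1$-jets at $x$ in case (1), and separates two very general points in case (2). Its sections push forward to sections of $K_W+L$.
\end{proof}

For $t\geq0$, let $B_x(t)$ be the intersection of the supports of all effective $D\sim_{\bQ}H$ with $\mult_xD>t$. These closed sets increase with $t$. The \emph{successive minima} of $H$ are
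$$\eps_i=\inf\{t\geq0 : \operatorname{codim}_xB_x(t)<i\},\qquad 1\leq i\leq d,$$
where $x$ is very general. They satisfy $\eps_1\geq\cdots\geq\eps_d$.

\begin{thm}\label{thm:minima}
Let $x\in W$ be very general.
\begin{enumerate}
\item \textup{(\cite{AI})} We have $\eps_d=\eps(H;x)$ and $H^d\leq d!\,\eps_1\cdots\eps_d$.
\item \textup{(\cite[Proposition 2.3]{EKL}, \cite[Lemma 1.3]{Nak}, \cite{AI})} Let $Z$ be an irreducible component of $B_x(t)$ through $x$. Then every effective $D\sim_{\bQ}H$ satisfies $\mult_ZD\geq\mult_xD-t$.
\end{enumerate}
\end{thm}

We also need subadjunction in the following form.

\begin{thm}[{\cite[Theorem 4.2]{HMX}}]\label{thm:subadj}
Let $M$ be a projective klt variety, $\Delta$ an effective $\bQ$-Cartier $\bQ$-divisor, and $Z\subset M$ a subvariety with normalization $W$. Suppose that $(M,\Delta)$ has a unique non-klt place with center $Z$, and that this place has log discrepancy zero. Then $(K_M+\Delta)|_W-K_W$ is pseudo-effective.
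\end{thm}

\subsection{Setting}\label{setting}
Let $V$ be as in Theorem \ref{main}, and write $\rho_j=\rho_j(V)$. The canonical ring $R=\bigoplus_kR_k$ is finitely generated by \cite{BCHM}. We may assume that $V\to X=\Proj R$ is a morphism. Put
$$Y=\Proj R[x_0],\qquad \deg x_0=1,\qquad H=\{x_0=0\}.$$
Then $Y$ is a normal projective variety of dimension $n+1$, and $H\cong X$ is an ample $\bQ$-Cartier prime divisor. Its complement is the affine cone $\Spec R$, with vertex $o$. The functions with poles bounded by $mH$ form the space
$$R_{\leq m}=R_0\oplus\cdots\oplus R_m.$$

The weighted blow-up $\widetilde Y\to Y$ of $o$ has an exceptional divisor $E\cong X$ and a projection $p\colon\widetilde Y\to X$. Locally on $X$, let $X^\sharp\to X$ be the index one cover, of degree $a$, and let $\nu$ be a semi-invariant generator of $K_{X^\sharp}$. Then
$$\widetilde Y=(X^\sharp\times\bP^1_w)/\mu_a,\qquad H=\{w=0\},\qquad E=\{w=\infty\},$$
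where $\mu_a$ fixes $w\nu$. An element $h\nu^k\in R_k$ is the function $hw^{-k}$. The expressions
$$\vartheta=w\nu,\qquad d\vartheta=dw\wedge\nu$$
define a rational $n$-form and a rational $(n+1)$-form on $Y$. The quotient map is \'etale in codimension one, so $\widetilde Y$ is klt and
$$K_{\widetilde Y}=\dv(d\vartheta)=-2E,\qquad K_Y=0,\qquad H-E\sim_{\bQ}p^*K_X.$$
We call the images in $Y$ of the fibers of $p$ \emph{lines}. A general line has $H$-degree $1$.

\begin{lem}\label{lem:forms}
Let $W'\to Y$ be a morphism from a smooth variety whose image contains a general point of $Y$. Let $D\subset W'$ be a prime divisor that is not mapped to $o$. Then the pull-backs of $\vartheta$ and $d\vartheta$ are regular along $D$. If $D$ is mapped into $H$, the pull-back of $\vartheta$ vanishes along $D$.
\end{lem}

\begin{proof}
The induced map $W'\dashrightarrow V$ is a morphism at the generic point of $D$. Let $\nu_V$ generate $K_V$ near the image of this point, and write $\vartheta=w_V\nu_V$. Since $X$ has canonical singularities, $\nu^a=u\nu_V^a$ with $u$ regular. Hence $w_V^a=uw^a$. The function $w^a$ is a local equation of $aH$ on $Y\setminus\{o\}$. So $w_V$ is regular along $D$, and it vanishes along $D$ if $D$ is mapped into $H$.
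\end{proof}

From now on $x\in Y$ is a very general point, and $\eps_1\geq\cdots\geq\eps_{n+1}$ are the successive minima of $H$. Set
$$T=\frac1{\eps_{n+1}},\qquad \delta_c=\eps_c-\eps_{c+1}\quad(1\leq c\leq n),\qquad m_0=\lceil(n+3)T\rceil.$$
The line through $x$ shows that $T\geq1$, so $m_0\leq(n+4)T$. By Lemma \ref{lem:adjoint}(1) and $K_Y=0$,
\begin{equation}\label{eq:immersion}
\text{the functions in $R_{\leq m_0}$ define an immersion at $x$.}
\end{equation}

\subsection{The subvariety attached to a gap}

\begin{lem}\label{lem:gap}
Suppose that $T\delta_c>4$, and put $\kappa=3n/\delta_c$. Then there is a subvariety $Z\subset Y$ of codimension $c$ through $x$, with normalization $W$, such that:
\begin{enumerate}
\item $K_W\leQ\kappa H|_W$;
\item through a general point $z\in W$ there is an irreducible curve $C\subset W$ with $T\,(H\cdot C)<2\mult_zC$;
\item if $c=1$, then $H^n\cdot Z\leq2H^{n+1}/\delta_1$.
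\end{enumerate}
\end{lem}

\begin{proof}
Put $t=\eps_{c+1}+\delta_c/4$ and $t'=\eps_c-\delta_c/4$. Both $B_x(t)$ and $B_x(t')$ have codimension $c$ at $x$, and the first is contained in the second. So they have a common irreducible component $Z$ of codimension $c$ through $x$.

For sufficiently divisible $l$, let $\Lambda\subseteq|lH|$ be the system of divisors with multiplicity greater than $lt'$ at $x$. Its base locus is $B_x(t')$. By Theorem \ref{thm:minima}(2), every member of $\Lambda$ has multiplicity at least $l\delta_c/2$ along $Z$. This gives (3).

Let $z\in Z$ be a smooth point of both $Y$ and $Z$ that lies on no other component of $B_x(t')$. Since $\eps(H;z)\leq1/T$, there is an irreducible curve $C\subset Y$ with $T(H\cdot C)<2\mult_zC$. Then
$$lH\cdot C<\tfrac12\,l\delta_c\mult_zC,$$
so every member of $\Lambda$ contains $C$. Hence $C\subset Z$, and its birational transform on $W$ satisfies (2).

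At the generic point of $Z$, the base ideal of $\Lambda$ is primary to the maximal ideal and has log canonical threshold at most $2c/(l\delta_c)$. Take a general combination of members of $\Lambda$ and apply tie-breaking \cite[\S8.7]{Kol07}. As $2c<3n$, we obtain an effective $\Delta\sim_{\bQ}\lambda H$ with $\lambda<\kappa$ that has a unique non-klt place with center $Z$, of log discrepancy zero.

Apply Theorem \ref{thm:subadj} on $\widetilde Y$ to the pull-back of $\Delta$ and the strict transform of $Z$. This strict transform is not contained in $E$, and $K_{\widetilde Y}=-2E$. After pushing forward to $W$, we find that $\lambda H|_W-K_W$ is pseudo-effective. Since $H|_W$ is ample and $\lambda<\kappa$, (1) follows.
\end{proof}

\subsection{Pole orders of regular functions}\label{poles}
This subsection is independent of \S\ref{setting}. Let $W$ be a normal projective variety of dimension $d\geq2$. Let $H$ be an effective ample $\bQ$-divisor on $W$, with reduced support $S$. Suppose that for some integer $m>0$:
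\begin{itemize}
\item[(a)] $K_W+S\leQ mH$;
\item[(b)] $y_1,\dots,y_d$ are algebraically independent rational functions with $\dv y_i+mH\geq0$.
\end{itemize}
Put
$$f=y_d,\qquad b=\bigl((2d+3)m\bigr)^d\,H^d.$$
Let $U$ be the \'etale locus of $(y_1,\dots,y_d)\colon W\setminus S\to\mathbb A^d$, and write $U_t=U\cap\{f=t\}$. For a morphism from a normal variety to a smooth variety, the inclusion of the \'etale locus is an affine morphism \cite{Stacks}. Since $W\setminus S$ is affine, so is $U$.

\begin{lem}\label{lem:betti}
For very general $t$, we have $\dim H^{d-1}(U_t,\bQ)\leq b$.
\end{lem}

\begin{proof}
The derivations $\partial_i=\partial/\partial y_i$ act on $\OO(U)$. They make it a module over the commutative polynomial ring
$$\mathcal P=\bC[\partial_1,\dots,\partial_{d-1},f].$$

{\bf Step 1.} We show that this module has rank at most $b$.

Write $dy=dy_1\wedge\cdots\wedge dy_d$. For any rational functions $h_1,\dots,h_d$ and any prime divisor $D$,
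\begin{equation}\label{eq:log}
\ord_D(dh_1\wedge\cdots\wedge dh_d)\geq\sum_i\ord_Dh_i-1.
\end{equation}
Hence $Q=\dv(dy)+S+d\,mH$ is effective. Put $L=2Q+mH$. The components of $L$ are exactly the prime divisors disjoint from $U$, and $L\leQ(2d+3)mH$ by (a). So $\OO(U)$ is the union of the spaces $\Gamma_k=\{h:\dv h+kL\geq0\}$, and
$$\dim\Gamma_k\leq(b+o(1))\,k^d/d!.$$

Clearly $f\Gamma_k\subseteq\Gamma_{k+1}$. The form $(\partial_ih)\,dy$ is obtained from $dy$ by replacing $dy_i$ with $dh$. So \eqref{eq:log} gives
$$\ord_D\partial_ih\geq\ord_Dh-(d-1)m\ord_DH-1-\ord_D(dy).$$
If $D\subseteq S$, the loss is at most $\ord_DQ$. If $D$ is another component of $L$, the loss is $1+\ord_DQ\leq2\ord_DQ$. Thus $\partial_i\Gamma_k\subseteq\Gamma_{k+1}$.

If $\Gamma_{k_0}$ contains $e$ elements that are independent over $\mathcal P$, then $e\binom{k+d}{d}\leq\dim\Gamma_{k_0+k}$ for all $k$. Hence $e\leq b$.

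{\bf Step 2.} We compare the rank with the Betti number.

The module $\OO(U)$ is countably generated. So its fiber at a very general point of $\Spec\mathcal P$ has dimension at most its rank. This fiber is
$$\OO(U_t)\Big/\sum_{i<d}(\partial_i+c_i)\OO(U_t),$$
which is the top cohomology of the twisted de Rham complex $(\Omega^\bullet(U_t),\,d+d\ell\wedge)$ for $\ell=\sum_{i<d}c_iy_i$.

For a regular function $\ell$ on a smooth affine variety, the twisted de Rham complex computes the cohomology relative to a general fiber of $\ell$ (\cite{Sab}; see also \cite{DS}). Therefore $\dim H^{d-1}(U_t,\ell^{-1}(u);\bC)\leq b$ for general $u$. The fiber $\ell^{-1}(u)$ is affine of dimension $d-2$, so it has no cohomology in degree $d-1$. Hence the relative group surjects onto $H^{d-1}(U_t,\bC)$.
\end{proof}

\begin{prop}\label{prop:poles}
Assume \textup{(a)} and \textup{(b)}. Let $\Omega$ be a nonzero rational $d$-form on $W$ whose pull-back to a resolution has poles only over a finite subset of $W\setminus S$. Then every component $D$ of $S$ satisfies
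$$-\ord_Df\leq(3b)^{10/9}\,(1+\ord_D\Omega).$$
\end{prop}

\begin{proof}
Take a resolution $W'\to W$ on which $f$ is a morphism to $\bP^1$ and $f^*(\infty)+\dv\Omega$ has simple normal crossing support. The function $f$ is regular on $W\setminus S$, so the poles of $\Omega$ lie in finitely many fibers other than $f^{-1}(\infty)$. Write $f^*(\infty)=\sum N_iD_i$ and put
$$\alpha=\min_i\frac{1+\ord_{D_i}\Omega}{N_i}>0.$$
Let $N$ be the denominator of $\alpha$. Since $\alpha\geq1/N$, it suffices to show that $N\leq(3b)^{10/9}$.

{\bf Step 1.} We find a variation of Hodge structure of rank at most $b$ that contains the holomorphic top forms of the fibers.

Let $U'\subseteq W'$ be the preimage of $U$. The morphism $U'_t\to U_t$ is proper and birational between smooth varieties, for general $t$. Restriction followed by push-forward gives a morphism of mixed Hodge structures
$$H^{d-1}_{\rm prim}(W'_t,\bQ)\longrightarrow H^{d-1}(U'_t,\bQ)\longrightarrow H^{d-1}(U_t,\bQ).$$
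A nonzero holomorphic form on a smooth projective variety has nonzero class on every dense open subset. So the kernel has no $(d-1,0)$ part.

Over a dense open subset of $\bP^1$ these kernels form a subvariation. Its orthogonal complement $\mathbb T$ is a polarized variation of $\bQ$-Hodge structure containing $H^{d-1,0}(W'_t)$. By Lemma \ref{lem:betti}, its rank is at most $b$.

{\bf Step 2.} We show that the monodromy of $\mathbb T$ at $\infty$ has an eigenvalue of order $N$.

Let $\tau=1/f$. On a small punctured disc $\mathbb D^*$ around $\tau=0$, the relative form $\omega=\Omega/d\log\tau$ is a holomorphic section of $\mathbb T\otimes\OO$. Its Hodge norm is its $L^2$ norm on the fibers. By Fubini's theorem, up to a constant factor,
\begin{equation}\label{eq:fubini}
\int_{\mathbb D^*}\|\omega\|^2\,|\tau|^{-2\sigma}\,|d\log\tau|^2=\int_{f^{-1}(\mathbb D^*)}|f|^{2\sigma}\,|\Omega|^2.
\end{equation}
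The right side is finite exactly when $\sigma<\alpha$.

We use Schmid's norm estimates \cite{Sch}. The canonical extension of $\mathbb T\otimes\OO$ has a frame $e_j$ for which
$$\Bigl\|\sum_jh_je_j\Bigr\|\quad\text{and}\quad\max_j|h_j|\,|\tau|^{\beta_j}$$
agree up to constants and powers of $|\log|\tau||$. Here the $\beta_j$ are rational, and the $e^{2\pi i\beta_j}$ are the eigenvalues of the monodromy.

Write $\omega=\sum h_je_j$. The $h_j$ are meromorphic at $\tau=0$, because \eqref{eq:fubini} is finite for $\sigma=0$. Comparing the convergence thresholds of the two sides gives
$$\alpha=\min_j\,(\ord_0h_j+\beta_j).$$
So $e^{2\pi i\alpha}$ is an eigenvalue.

{\bf Step 3.} We bound $N$.

The monodromy is defined over $\bQ$, so Euler's function satisfies $\phi(N)\leq b$. The ratio $\phi(N)/N^{9/10}$ is at least the product of the numbers $(l-1)l^{-9/10}$ over the primes $l$ dividing $N$. These exceed $1$ for $l\geq7$, and their product over $l=2,3,5$ exceeds $1/3$. Hence $N^{9/10}\leq3b$.
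\end{proof}

\section{\bf Birationality of pluricanonical maps}

We return to the notation of \S\ref{setting}. The first lemma reduces the theorem to an upper bound for $T$.

\begin{lem}\label{lem:reduction}
If $P_k(V)\geq1$, then $r(V)\leq4nkT$. In all cases, $r(V)\leq(4n)^2T^2$.
\end{lem}

\begin{proof}
Let $0\neq s\in R_k$. Then $s(x)\neq0$, so the hypersurface $\{s=s(x)x_0^k\}$ of $Y$ avoids $o$. It is finite of degree $k$ over $X$, and \'etale at $x$.

Let $C\subset X$ be an irreducible curve through $p(x)$, and let $\widetilde C$ be its preimage in this hypersurface. Since $H\sim_{\bQ}p^*K_X$ away from $o$,
$$k\,(K_X\cdot C)=H\cdot\widetilde C\geq\frac{\mult_x\widetilde C}{T}=\frac{\mult_{p(x)}C}{T}.$$
Thus $\eps(K_X;p(x))\geq1/(kT)$. By Lemma \ref{lem:adjoint}(2), $\varphi_m$ is birational whenever $m-1>2nkT$. Hence $r(V)\leq2nkT+2\leq4nkT$.

By \eqref{eq:immersion}, $P_k(V)\geq1$ for some $k$ with $1\leq k\leq m_0\leq4nT$. This gives the second assertion.
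\end{proof}

Put
$$q=4n,\qquad B=q^{5n}\rho.$$
For $n\geq2$ we have
\begin{equation}\label{eq:constants}
\max\{12n^2,\ 24n,\ (2n+5)(n+4)\}\leq q^2,\qquad 12\,(n+1)!\leq q^{n+1}.
\end{equation}
If $T\leq4\rho_{n-1}$, both parts of Theorem \ref{main} follow at once from Lemma \ref{lem:reduction}. So from now on we assume that
\begin{equation}\label{eq:large}
T>4\rho_{n-1}.
\end{equation}

\subsection{The case when $Z$ does not dominate $X$}

\begin{prop}\label{prop:proper}
Suppose that $T\delta_c>4$, and let $Z$ be as in Lemma \ref{lem:gap}. Let $F\subseteq X$ be the closure of $p(Z\setminus\{o\})$. If $F\neq X$, then $j=\dim F$ is positive and $T\delta_c<12n\rho_j$.
\end{prop}

\begin{proof}
Let $z\in W$ be general, and let $C$ be the curve of Lemma \ref{lem:gap}(2). Since $T>2$, the curve $C$ is not a line. So $p(C)$ is a curve and $j\geq1$. The subvariety $F$ contains the very general point $p(x)$, so $g=g(F)\leq\rho_j$.

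Let $F'$ be a smooth model of $F$ that maps to $V$. We claim that there is an injection, preserving ratios of sections,
\begin{equation}\label{eq:inject}
H^0(F',gK_{F'})\hookrightarrow H^0\bigl(W,\lfloor g(K_W+H|_W)\rfloor\bigr).
\end{equation}
If $\dim Z=j$, it is given by pulling back forms.

Otherwise $Z$ is the cone over $F$. Then $W$ is birational to the $\bP^1$-bundle $P\to F'$ that compactifies $K_V|_{F'}$. Let $P_0$ and $P_\infty$ be its two disjoint sections. The divisor $K_P+P_0+P_\infty$ is the pull-back of $K_{F'}$, and the pair $(P,P_0+P_\infty)$ is canonical. So a section of $gK_{F'}$ gives a $g$-canonical form on $P$ with poles of order at most $g$ along $P_0$ and $P_\infty$, and with no pole along any other divisor over $P$. On $W$, the divisor $P_\infty$ is contracted to a point, while $P_0$ is a component of $H|_W$ with coefficient one. This proves \eqref{eq:inject}.

Let $G\geq0$ be the divisor of one of these sections. By Lemma \ref{lem:gap}(1), $G\leQ g(\kappa+1)H|_W$. The $g$-canonical map of $F$ is defined and quasi-finite at the general point $p(z)$. So some function with poles bounded by $G$ is nonconstant on $C$. Lemma \ref{lem:function} now gives
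$$T<2\rho_j(\kappa+1).$$
By \eqref{eq:large}, $2\rho_j<T/2$. Hence $T<4\rho_j\kappa=12n\rho_j/\delta_c$.
\end{proof}

\begin{cor}\label{cor:minima}
We have $T\eps_2\leq12n^2\rho_{n-1}$ and $T^n\eps_2\cdots\eps_{n+1}\leq q^{2n-2}\rho$.
\end{cor}

\begin{proof}
Let $2\leq c\leq n$. A subvariety of codimension $c$ in $Y$ has dimension $n+1-c<n$, so it cannot dominate $X$. By Proposition \ref{prop:proper}, $T\delta_c\leq12n\rho_{n+1-c}$; this also holds trivially if $T\delta_c\leq4$. Since $\rho_j$ is nondecreasing in $j$,
$$T\eps_c=1+\sum_{i=c}^nT\delta_i\leq12n^2\rho_{n+1-c}.$$
Multiply these inequalities, and use $T\eps_{n+1}=1$ and \eqref{eq:constants}.
\end{proof}

\subsection{The case when $Z$ dominates $X$}
Only the first gap remains. Here no proper subvariety of $V$ is available, and we use Proposition \ref{prop:poles} instead.

\begin{prop}\label{prop:first}
We have $T\eps_1\leq q^2B^{10/9}$.
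\end{prop}

\begin{proof}
We may assume that $T\eps_1>24n^2\rho_{n-1}$. By Corollary \ref{cor:minima},
$$\delta_1>\eps_1/2,\qquad T\delta_1>12n^2\rho_{n-1}.$$
Let $Z$ be the divisor given by Lemma \ref{lem:gap} for $c=1$, with normalization $W$. By Proposition \ref{prop:proper}, $Z$ dominates $X$. Lemma \ref{lem:gap}(3), Theorem \ref{thm:minima}(1) and Corollary \ref{cor:minima} give
\begin{equation}\label{eq:degree}
T^n\,(H^n\cdot Z)\leq\frac{4T^nH^{n+1}}{\eps_1}\leq4\,(n+1)!\,q^{2n-2}\rho.
\end{equation}

{\bf Step 1.} We check the hypotheses of Proposition \ref{prop:poles} for $W$, $H|_W$ and $m=m_0$.

The map $W\dashrightarrow X$ is generically finite, so $\Omega=\vartheta|_W$ is a nonzero $n$-form. By Lemma \ref{lem:forms}, its pull-back to a resolution has poles only over the finite preimage of $o$ in $W$. The same lemma shows that
$$\dv\Omega\geq S,$$
where $S$ is the reduced support of $H|_W$. Hence
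$$K_W+S\sim\dv\Omega+S\leq2\dv\Omega\leQ2\kappa H|_W.$$
As $2\kappa=6n/\delta_1\leq T\leq m_0$, condition (a) holds.

By \eqref{eq:immersion}, the restrictions of the functions in $R_{\leq m_0}$ generate a field of transcendence degree $n$. So any nonconstant restriction $f$ can be completed to a system as in (b). By \eqref{eq:degree} and \eqref{eq:constants}, the number $b$ of \S\ref{poles} satisfies
$$3b\leq q^{2n}\cdot12\,(n+1)!\cdot q^{2n-2}\rho\leq B.$$

{\bf Step 2.} We bound the gap.

Let $f$ be as above. Proposition \ref{prop:poles} bounds the pole divisor of $f$ by $B^{10/9}(\dv\Omega+S)$. Hence
$$\dv f+G\geq0,\qquad\text{where }G=\lfloor2B^{10/9}\dv\Omega\rfloor\leQ2\kappa B^{10/9}H|_W.$$
The divisor $G$ does not depend on $f$.

Let $z\in W$ be general, and let $C$ be the curve of Lemma \ref{lem:gap}(2). The functions in $R_{\leq m_0}$ define an immersion at $z$, so one of them is nonconstant on $C$. By Lemma \ref{lem:function}, $T<4\kappa B^{10/9}$. Therefore
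$$T\eps_1<2T\delta_1<24nB^{10/9}\leq q^2B^{10/9},$$
as required.
\end{proof}

\subsection{The cone itself}
So far we have bounded only the ratios of the successive minima. The form $d\vartheta$ bounds their common scale.

\begin{prop}\label{prop:T}
We have $T\leq q^{10/3}B^{190/81}$.
\end{prop}

\begin{proof}
By \eqref{eq:immersion}, there is a nonzero homogeneous element of $R$ of positive degree at most $m_0$. Some power $f$ of it has degree $k$ with $m_0/2<k\leq m_0$. In particular $k\geq T$, and $f$ has a pole of order $k$ along $H$.

Apply Proposition \ref{prop:poles} with $W=Y$, $m=m_0$ and $\Omega=d\vartheta$. Condition (a) holds because $K_Y=0$ and $S=H$. Condition (b) can be met by \eqref{eq:immersion}, and the condition on $\Omega$ is Lemma \ref{lem:forms}. Since $\ord_H\Omega=0$, we get $T\leq k\leq(3b)^{10/9}$.

By \eqref{eq:constants}, Theorem \ref{thm:minima}(1), Corollary \ref{cor:minima} and Proposition \ref{prop:first},
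\begin{align*}
3b&\leq3q^{2n+2}\,T^{n+1}H^{n+1}\\
&\leq q^{2n+2}\cdot3\,(n+1)!\cdot q^{2n-2}\rho\cdot q^2B^{10/9}\leq q^3B^{19/9}.
\end{align*}
The assertion follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
As noted above, we may assume \eqref{eq:large}.

(1) Lemma \ref{lem:reduction} and Proposition \ref{prop:T} give
$$r(V)\leq q^2T^2\leq q^{26/3}B^{380/81}=q^{26/3+1900n/81}\,\rho^{380/81}\leq q^{28n}\rho^5,$$
where the last inequality uses $n\geq2$.

(2) Let $0\neq s\in R_k$. Then $s-s(x)x_0^k$ is a nonzero section of $kH$ vanishing at $x$, so $\eps_1\geq1/k$. By Proposition \ref{prop:first}, $T\leq kq^2B^{10/9}$. Lemma \ref{lem:reduction} then gives
$$r(V)\leq qkT\leq q^{3+50n/9}k^2\rho^{10/9}\leq q^{8n}k^2\rho^{10/9}.$$
This proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor}}
The canonical map of a curve of genus at least two is finite, so $\rho_1=1$.

(1) Subvarieties of $V$ form countably many families. So there is a covering family of proper subvarieties whose very general member $F$ has $g(F)=\rho_{n-1}$. After cutting down its base, we may assume that the total space is generically finite over $V$.

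The preimage of a very general very ample divisor of the base (a very general point, if the base is a curve) maps birationally onto a prime divisor $D\subset V$. These divisors cover $V$, and $D$ is birationally fibered with very general fiber $F$. By \eqref{eq:restrict}, applied to $D$ and to $V$,
$$\rho_{n-1}=g(F)\leq g(D)\leq r(D)\leq r(V).$$
Now use $\rho\leq\rho_{n-1}^{\,n-2}$ in Theorem \ref{main}(1).

(2) Taking products with a curve shows that $r_j\leq r_{j+1}$. Hence $\rho_j\leq r_j$ for all $j$, and Theorem \ref{main}(1) applies. \qed

\end{document}
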